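\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CE}{\mathcal E}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CD}{\mathcal D}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\D}{\partial}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
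\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Superrigidity for Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a period map on a moduli space of $G$-covers of curves of large genus comes from the Jacobian of the cover as soon as its monodromy around one specific boundary divisor is unipotent. There is no restriction on the rank or on the weight.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about holomorphic maps from moduli spaces of covers to moduli spaces of Hodge structures. Fix a finite group $G$. By a {\em Hurwitz space} $\CH$ of type $(G,g,r)$ we mean a connected component of the moduli space of connected $G$-covers $\tilde X\to X$, where $X$ is a closed Riemann surface of genus $g$ with $r$ marked points and the cover is unramified away from those points. It is an orbifold whose universal cover is the Teichm\"uller space $\mathcal T_{g,r}$. A {\em period map} on $\CH$ is the equivariant holomorphic map $\Phi:\mathcal T_{g,r}\to\CD$ to a period domain defined by a polarized integral variation of Hodge structure on $\CH$. Every smooth projective family over $\CH$ gives rise to such maps.

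The first example is the Jacobian of $\tilde X$. Its monodromy is the {\em Prym representation}
$$\Psi:\pi_1(\CH)\to\Sp(V)^G,\qquad V=H_1(\tilde X,\C),$$
and its period map $\Jac$ takes values in the fixed locus $\mathfrak H^G$ of $G$ in Siegel space. This locus is a symmetric domain, homogeneous under $P(\R)^0$, where $P$ is the commutator subgroup of the centralizer $\Sp(V)^G$. We call $\Phi$ a {\em covering construction} if $\Phi=\phi\circ\Jac$, where $\phi:\mathfrak H^G\to\CD$ is holomorphic and equivariant under a homomorphism of Lie groups defined on a finite cover of $P(\R)^0$. Such maps are obtained from $H_1(\tilde X)$ by linear algebra.

Let $\Delta$ be the boundary divisor of $\CH$ along which $X$ acquires a single node, the cover is unramified over the node, and $\tilde X$ remains irreducible. We show that covering constructions can be recognized by looking at this divisor alone.

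\begin{thm}\label{main}
Given $G$ and $r$ there is $g_0$ such that the following holds for every Hurwitz space $\CH$ of type $(G,g,r)$ with $g\ge g_0$. Every period map on $\CH$, of any rank and any weight, whose monodromy around $\Delta$ is unipotent is a covering construction.
\end{thm}

The theorem applies to every smooth projective family over $\CH$, of any dimension, with semistable reduction at the generic point of $\Delta$. Nothing is assumed along the other boundary divisors. The hypothesis at $\Delta$ cannot be dropped, and some condition on $g$ is needed: see the examples in the last section. We do not make $g_0$ explicit.
\medskip

Let us recall the context. Improving on \cite{AAS}, De Pool and Souto \cite{DS} showed that non-constant holomorphic maps $\CM_{g,r}\to\CM_{g',r'}$ are forgetful if $g\ge4$ and $g'\le3\cdot2^{g-3}$. For larger targets covers appear, and McMullen asked whether they account for all maps from $\CM_g$ to moduli spaces of curves and of abelian varieties \cite[Question 4.5]{Farb2}. Rigidity theorems for Jacobians and Prym varieties are proved in \cite{Farb1,Servan,Zhong,Morris}. The usual first step is to classify the possible monodromies in a range of dimensions bounded in terms of $g$. For instance, Kim and Wan \cite{KW} prove that, for large $g$, irreducible representations of the mapping class group of dimension polynomial in $g$ factor through $\Sp_{2g}(\Z)$.

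Because of its hypothesis at $\Delta$, Theorem \ref{main} does not settle McMullen's question. It settles the semistable form of that question for all period domains and, in large genus, over all Hurwitz spaces. We also begin by classifying monodromies, but with no bound on their dimension. The outcome is an analogue of Margulis superrigidity in which $P$ plays the role of the ambient Lie group.

\begin{thm}\label{thm super}
Let $\CH$ be as in Theorem \ref{main}, and let $\rho:\pi_1(\CH)\to\GL_n(\C)$ be a representation whose Zariski closure has semisimple identity component. Suppose that $\rho$ is unipotent around $\Delta$. Then the identity component of the Zariski closure of the image of $\rho\oplus\Psi$ maps onto $P$ with finite kernel.
\end{thm}

In other words, on a subgroup of finite index, $\rho$ is the restriction of an algebraic representation of a finite cover of $P$. In particular $\rho(\ker\Psi)$ is finite.

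For general $G$ we have no generators for $\ker\Psi$, so we cannot check element by element that this kernel dies. Instead we find a copy of $V$ inside $\rho$, as the abelianization of a group of mapping classes which push a curve around the surface. The terms in the next statement are defined in Section \ref{sec prelim}.

\begin{thm}\label{thm push}
Let $\CH$ be as in Theorem \ref{main}, and let $\rho$ be any finite-dimensional complex representation of $\pi_1(\CH)$ which is unipotent around $\Delta$. Then the pushing group of every special pair of curves has unipotent image.
\end{thm}

The reason is geometric. Attach a curve $A$ of genus two to another curve by identifying points $p$ and $q$. If we change the coordinate at $p$ used to open the node, then $q$ moves to first order. Hence a Higgs field which detected the motion of $q$ would produce a holomorphic affine connection on $A$, and there is none.

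Once Theorem \ref{thm push} is known, conjugation on the pushing groups shows that the restriction of $\rho$ to a subsurface is built out of $V$, up to extensions. Monodromy weight filtrations rule out the extensions, and a dimension count in the Lie algebra takes us from subsurfaces to the whole surface.

Several ideas are borrowed. Keel \cite{Keel} used a first-order neighborhood in the boundary to show that the cotangent line is not semiample. Studying representations of mapping class groups by deforming them to variations of Hodge structure is the method of Landesman and Litt \cite{LL}. The conjugation argument is in the spirit of \cite{FP}, and weight filtrations of Dehn twists were studied by Hain \cite{Hain}. All the analysis rests on the work of Simpson and Mochizuki.
\medskip

Section \ref{sec prelim} contains the facts about mapping class groups of covers that we need. Theorem \ref{thm push} is proved in Section \ref{sec push}, and Theorems \ref{thm super} and \ref{main} in Section \ref{sec main}.

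\section{Mapping class groups of covers}\label{sec prelim}

From now on $G$ and $r$ are fixed, and $g$ is large in terms of them.

\subsection{Preliminaries}
Let $S$ be an oriented surface of genus $g$ with $r$ punctures and one boundary component, on which we place the base point. Mapping classes fix the punctures and fix the boundary pointwise, and $T_a$ is the Dehn twist about $a$. For a subsurface $\Sigma$ we also write $\Mod(\Sigma)$ for the image of this group in $\Mod(S)$. We use standard facts from \cite{FM} freely.

Let $\mu:\pi_1(S)\to G$ be an epimorphism killing $\D S$, and let $\tilde S$ be the associated cover. Set
$$\Gamma=\{f\in\Mod(S):\mu\circ f_*=\mu\},\qquad \Gamma(\Sigma)=\Gamma\cap\Mod(\Sigma).$$
The elements of $\Gamma$ are the mapping classes with a lift to $\tilde S$ which is the identity on $\D\tilde S$.

Let $\CH^1$ be the space of covers in $\CH$ together with a non-zero tangent vector to $\tilde X$ not lying over a marked point. This is a smooth quasi-projective variety, and $\pi_1(\CH^1)=\Gamma$ for a suitable $\mu$. The fibers of $\CH^1\to\CH$ are connected, so $\Gamma$ surjects onto $\pi_1(\CH)$. It thus suffices to prove our theorems for representations of $\Gamma$.

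A {\em tail} is a connected subsurface with one boundary component and no punctures. It is {\em split} if the cover is trivial over it. A {\em split handle} is a split tail of genus $1$, and a {\em block} is a split tail of genus $3$. We write $\Sigma\bs\Sigma'$ for a regular neighborhood of two disjoint one-holed subsurfaces and an arc joining them. If both are split tails, so is $\Sigma\bs\Sigma'$.

A {\em split curve} is a non-separating curve in a split handle. The twists about split curves generate a normal subgroup
$$\CN\lhd\Gamma,$$
which contains the mapping class group of every split tail.

Suppose that $a$ is a boundary component of $\Sigma$ with $\mu(a)=1$, and let $\hat\Sigma$ be obtained by capping it with a disk. The kernel $K(\Sigma,a)$ of $\Mod(\Sigma)\to\Mod(\hat\Sigma)$ is a central extension of $\pi_1(\hat\Sigma)$ by $\langle T_a\rangle$. A simple loop lifts to $T_dT_{d'}^{-1}$, where $d,d'\subset\Sigma$ are its two push-offs. We denote by $K_\mu(\Sigma,a)$ the preimage of $\ker\mu\subset\pi_1(\hat\Sigma)$.

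A {\em special pair} in a block $Z$ is a pair of non-separating curves $a_1,a_2\subset Z$ which bound a pair of pants together with $\D Z$. They cut $S$ into a piece of genus $2$ contained in $Z$ and a second piece $B$. The {\em pushing group} of the pair is $K_\mu(B,a_1)$.

Finally, let $a,b$ be standard generators of a handle, and let $w$ be a loop in its complement. Pushing one side of $a$ along $w$ gives a homeomorphism which, modulo the normal closure of $a$, fixes the fundamental group of the complement and maps
\begin{equation}\label{eq slide}
b\mapsto bw.
\end{equation}
It follows that a non-separating curve $a$ is split if and only if $\mu(a)=1$ and the cover is connected over $S\setminus a$. So the loops around $\Delta$ are the twists about split curves.

\subsection{Blocks}
The following pigeonhole argument is a variant of one in \cite[\S6]{DT}. Set $\kappa=|G|(|G|+1)$.

\begin{lem}\label{lem handle}
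Every connected subsurface of genus at least $\kappa$ contains a split handle.
\end{lem}
\begin{proof}
In a tail of genus $|G|$ choose loops $x_1,\dots,x_{|G|}$, one in each handle, so that all the products $x_i\cdots x_j$ are simple and non-separating. Two of the elements $\mu(x_1\cdots x_j)$, $0\le j\le|G|$, agree. Hence the tail contains a non-separating curve killed by $\mu$.

In genus $\kappa$ we thus find $|G|+1$ disjoint handles with generators $a_i,b_i$ and $\mu(a_i)=1$. There are $i\ne j$ with $\mu(b_i)=\mu(b_j)$. The homeomorphism \eqref{eq slide} with $w=b_j^{-1}$ maps the $i$-th handle to a split one.
\end{proof}

\begin{lem}\label{lem connected}
Let $\Sigma$ be a connected subsurface of genus at least $2\kappa+5$. Any two blocks in $\Sigma$ are joined by a sequence of blocks in $\Sigma$ in which consecutive ones are disjoint. Moreover, $\Gamma(\Sigma)$ acts transitively on the isotopy classes of blocks in $\Sigma$.
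\end{lem}
\begin{proof}
Set $k=\kappa+2$. The graph of tails of genus $k$ in $\Sigma$, with edges given by disjointness, is connected by Putman's argument \cite{Putman}. Indeed, $\Mod(\Sigma)$ is transitive on the vertices. It is generated by the stabilizer of a vertex $U$ and one twist supported in a tail $U^+\supset U$ of genus $k+1$, and there is a vertex disjoint from $U^+$.

Every block lies in a tail of genus $k$, and every such tail contains a block by Lemma \ref{lem handle}. This gives the first claim. The second follows because disjoint blocks $Z,Z'$ are exchanged by an element of $\Mod(Z\bs Z')\subset\Gamma$.
\end{proof}

Every split curve lies in a block. So the twists about split curves are all conjugate in $\Gamma$.

By Lemma \ref{lem handle} we can fix a decomposition
$$S=Y_0\bs Z_1\bs\cdots\bs Z_m,$$
where the $Z_j$ are blocks and $Y_0$ has genus between $2\kappa+5$ and $2\kappa+7$. We assume that $m\ge5$, and set $Y_j=Y_0\bs Z_1\bs\cdots\bs Z_j$.

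\begin{lem}\label{lem generators}
The group $\Gamma$ is generated by $\Gamma(Y_1)$ and the groups $\Mod(Z_{j-1}\bs Z_j)$ with $2\le j\le m$.
\end{lem}
\begin{proof}
We show that the group $\Gamma'$ generated by $\Gamma(Y_{j-1})$ and $\Mod(Z_{j-1}\bs Z_j)$ equals $\Gamma(Y_j)$. Let $s\in\Mod(Z_{j-1}\bs Z_j)$ be a half twist exchanging the two blocks.

The group $K=K(Y_j\setminus Z_j,\D Z_j)$ lies in $\Gamma$, because $\mu$ factors through the collapse of $Z_j$. So the stabilizer of $Z_j$ in $\Gamma(Y_j)$ is $K\cdot\Gamma(Y_{j-1})\cdot\Mod(Z_j)$. Now $K$ is generated by pushes supported in $Z_{j-1}\bs Z_j$ and pushes supported in $s(Y_{j-1})$, and the latter lie in $s\Gamma(Y_{j-1})s^{-1}$. Hence $\Gamma'$ contains the stabilizer.

By Lemma \ref{lem connected} for $Y_j\setminus Z_j$, the stabilizer is transitive on the blocks in $Y_j$ disjoint from $Z_j$. One of them is $s(Z_j)$, so they all lie in the $\Gamma'$-orbit of $Z_j$. By Lemma \ref{lem connected} for $Y_j$, it follows that $\Gamma'$ is transitive on all blocks in $Y_j$. Thus $\Gamma'=\Gamma(Y_j)$.
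\end{proof}

\subsection{The subgroup generated by twists}
We now show that $\CN$ contains the pushing groups and has small quotient.

\begin{lem}\label{lem pushes}
Let $a$ be a split curve in the boundary of a connected subsurface $\Sigma$ which contains a split handle. Then $K_\mu(\Sigma,a)$ is generated by $T_a$ and elements $T_dT_{d'}^{-1}$, where $d,d'$ are disjoint split curves. In particular it lies in $\CN$.
\end{lem}
\begin{proof}
Let $R\subset\pi_1(\hat\Sigma)$ be generated by the simple loops which are non-separating in a split handle of $\hat\Sigma$. The push-offs of such a loop are split curves, so it suffices to show that $R=\ker\mu$.

The subgroup $R$ is normal, since inner automorphisms are realized by isotopies of $\hat\Sigma$. It contains the standard generators $a',b'$ of a split handle. So every element of $\ker\mu$ is congruent modulo $R$ to a loop $w\in\ker\mu$ in the complement of this handle. The homeomorphism \eqref{eq slide} for $a',b',w$ preserves $\mu$, and hence $R$. Therefore $b'w\in R$, and $w\in R$.
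\end{proof}

\begin{prop}\label{prop quotient}
The quotient $Q=\Gamma/\CN$ is virtually abelian.
\end{prop}
\begin{proof}
Perform surgery along one curve in each handle of $Z_2\bs\cdots\bs Z_m$. This gives a surface $S'$ of bounded genus, from which $S$ is recovered by attaching tubes along disks, which we call the feet. Let $\Sigma$ be $S'$ with the feet removed.

The kernel of $\Mod(\Sigma)\to\Mod(S')$ is the framed pure braid group of the feet. The braids all of whose strands lie in $\ker\mu$ form a subgroup of finite index. Forgetting the strands one at a time, we see that this subgroup is generated by the groups $K_\mu(\Sigma,a)$ of the individual feet. It thus lies in $\CN$ by Lemma \ref{lem pushes}. Also, $\Gamma(\Sigma)\supset\Gamma(Y_1)$ surjects onto $Q$ by Lemma \ref{lem generators}. We conclude that {\em if $\Sigma_0\subset\Sigma$ is such that $\Mod(\Sigma_0)\to\Mod(S')$ is onto, then the image of $\Gamma(\Sigma_0)$ has finite index in $Q$.}

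Take for $\Sigma_0$ the complement in $S'$ of a collar $O_0$ of the boundary and of disks $O_1,\dots,O_r$ around the punctures. Moving the $O_j$ by an isotopy, we arrange that for $1\le j\le r$ one tube joins $O_0$ to $O_j$, and that the feet of all other tubes lie in one disk in $O_0$. This disk and its tubes form a tail $U$.

Call the tuple of values of $\mu$ on standard generators of a tail its {\em marking}. We are free to choose the paths along which the feet enter the disk, and $\mu$ is surjective on $S'$. So we may assume that the marking of $U$ consists of the pairs $(1,x)$ for $x\in G$, followed by many pairs $(1,1)$.

Adding to $\Sigma_0$ bands through the first $r$ tubes gives a tail $\Sigma_1$ of bounded genus, disjoint from $U$. Base both tails on the boundary of $\Sigma_1\bs U$. Let $\nu$ be the marking of $\Sigma_1$, and let $\bar\nu$ be the same tuple read backwards. The marking of $U$ and the tuple $(\bar\nu,\nu,\bar\nu,\nu)$ both define epimorphisms from closed surface groups to $G$ which extend over handlebodies.

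By a theorem of Livingston \cite{Livingston} (see also \cite[\S6]{DT}), epimorphisms with the same class in $H_2(G,\Z)$ become equivalent under the mapping class group after adding enough pairs $(1,1)$. There are only finitely many possibilities for $\nu$. So for large $g$ we can choose generators in which $\Sigma_1\bs U$ has marking $(\nu,\bar\nu,\nu,\bar\nu,\dots)$.

We get two adjacent tails with the same marking $(\nu,\bar\nu)$, the first of which contains $\Sigma_0$. Since $\mu$ kills their boundaries, the half twist exchanging them lies in $\Gamma$. It moves $\Sigma_0$ off itself. Thus a subgroup of finite index in $Q$ commutes with one of its conjugates, and their intersection is abelian.
\end{proof}

\section{Proof of Theorem \ref{thm push}}\label{sec push}

We call a finite-dimensional complex representation of $\Gamma$ {\em $\Delta$-unipotent} if it maps twists about split curves to unipotent matrices.

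\subsection{Harmonic bundles}
We use the following known results. Here $M$ is a smooth quasi-projective variety, and $W(N)$ is the weight filtration of a nilpotent endomorphism $N$, centered at $0$.

\begin{enumerate}
\item[(H1)] A semisimple local system on $M$ carries a tame pure imaginary harmonic metric \cite{JZ,M3}. Its flat connection is then the sum of a unitary connection and of $\theta+\theta^*$, where $\theta$ is a Higgs field. Across a normal crossing divisor with unipotent local monodromy, the Higgs bundle extends canonically to a logarithmic Higgs bundle with nilpotent residues \cite[Theorem 4.1, Proposition 4.9]{M1}.
\item[(H2)] If the Higgs field of a harmonic bundle on a disk has eigenvalues bounded by $1$, then its norm on a smaller disk is bounded in terms of the rank and the radii only. This is Simpson's main estimate \cite[Proposition 2.1]{M4}.
\item[(H3)] Every connected component of $\Hom(\pi_1(M),\GL_n(\C))$ contains the monodromy of a polarized complex variation of Hodge structure \cite[Theorem 10.5]{M2}.
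\item[(H4)] Suppose that a semisimple local system has unipotent monodromies $e^{N_1},e^{N_2}$ around two intersecting branches $D_1,D_2$ of a normal crossing divisor. Then $\Gr^{W(N_1)}$ is a semisimple local system on the open stratum of $D_1$; this is part of Kashiwara's conjecture, proved in \cite{Sabbah,M3}. If $N_2$ acts as zero on $\Gr^{W(N_1)}$, then $W(N_1+N_2)=W(N_1)$ \cite[Theorem 1.2]{M1}.
\end{enumerate}

We apply them to $M=\CH^1$ and to the partial compactification $\CH^+$ in which $X$ is allowed to be a stable curve and the cover is unramified over the nodes. Unramified covers deform uniquely. So $\CH^+$ is \'etale over the bundle of non-zero tangent vectors on $\overline\CM_{g,r+1}$. It is a smooth orbifold with normal crossing boundary, and the local monodromies are the twists about the pinched curves. At orbifold points we work in \'etale charts.

\subsection{Opening a node}
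Fix a special pair $a_1,a_2$, with pushing group $K_\mu$, and pinch both curves. Give the component of genus $2$ the complex structure
$$A:\ y^2=x^6+1.$$
The automorphism $\iota(x,y)=(e^{2\pi i/3}x,-y)$ has no fixed points. We put the first node at a variable point $p\in A$ and the second one at $\iota(p)$.

On the other component fix a complex structure $C$, the marked points, the tangent vector and the second node. Let $C^\circ$ be the complement of these points. Fix also the gluing of the covers over the second node. The position of the first node on $C$, together with the gluing over it, is then a point $q$ of the $G$-cover $\tilde C^\circ$. We obtain a holomorphic map
$$f:A\times\tilde C^\circ\to\CH^+$$
into the intersection of two branches $D_1,D_2$ of the boundary.

Fix a nowhere vanishing holomorphic form $dw$ on $C^\circ$, with dual vector field $\D_q$, and a coordinate $v$ on $C$ centered at the second node. Given a local coordinate $z$ on $A$, open the nodes by the equations
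$$(z-z(p))(w-w(q))=t,\qquad (z\circ\iota^{-1}-z(p))\,v=s.$$
This extends $f$ to a map $f_z(p,q,t,s)$, defined for small $t,s$ when $q$ stays in a relatively compact set. To first order, a change of $z$ rescales $t$ and $s$ by a function of $p$ alone. So at $t=s=0$ the logarithmic tangent vector $\D_q$ does not depend on $z$.

Let $\Omega\subset\tilde C^\circ$ be a relatively compact domain onto which $\tilde C^\circ$ deformation retracts. For fixed $p$ and small non-zero $t,s$, the map $q\mapsto f_z(p,q,t,s)$ sends $\pi_1(\Omega)$ to a subgroup $\Pi\subset K_\mu$, and
\begin{equation}\label{eq Pi}
K_\mu=\Pi\cdot\langle T_{a_1}\rangle.
\end{equation}

\begin{lem}\label{lem nonsplit}
Fix $q$, and let $\ell$ be a holomorphic section of $f^*\Omega^1_{D_2}$ over $A\times\{q\}$. Then $\ell(\D_q)=0$.
\end{lem}
\begin{proof}
The function $c=\ell(\D_q)$ is holomorphic on $A$, hence constant. Let $\xi_z=\D_tf_z$ at $t=s=0$. This vector is tangent to $D_2$. Let $z'$ be another coordinate, and set
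$$u=\frac{dz'}{dz}(p),\qquad b=\frac12\,\frac{d\log u}{dz}.$$
Write $x=z-z(p)$, $x'=z'-z'(p)$ and $y=w-w(q)$, so that $x'=ux(1+bx+\cdots)$.

The equation $x'y=ut$ reads $x\tilde y=t$, where $\tilde y=y(1+bx+\cdots)$. On the gluing annulus in $C$ we have $\tilde y=y+bt+O(t^2)$. So, modulo $t^2$, opening the node with $z'$ and parameter $ut$ is the same as opening it with $z$ and parameter $t$ after moving $q$ by $-bt$. That is,
$$u\,\xi_{z'}=\xi_z-b\,\D_q.$$
Applying $\ell$ we get
$$\ell(\xi_{z'})\,dz'-\ell(\xi_z)\,dz=-\frac c2\,d\log\frac{dz'}{dz}.$$
If $c\neq0$, the forms $\frac2c\,\ell(\xi_z)\,dz$ define a holomorphic connection on $TA$. This is impossible, because $TA$ has degree $-2$.
\end{proof}

Now let $(\CE,\theta)$ be a logarithmic Higgs bundle defined near the image of $f$, with nilpotent residues $R_1,R_2$ along $D_1,D_2$. Set $\theta_q=\theta(\D_q)$. This is a holomorphic endomorphism of $f^*\CE$ which commutes with the residues.

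\begin{lem}\label{lem trace}
For all $q$ outside a discrete set the following holds. If $\eta$ is a holomorphic endomorphism of $f^*\CE$ over $A\times\{q\}$ commuting with $R_1$ and $R_2$, then $\tr(\eta\,\theta_q)=0$. In particular, $\theta_q$ is nilpotent everywhere.
\end{lem}
\begin{proof}
In a local frame, and in coordinates with $D_i=\{\tau_i=0\}$, write
$$\theta=R_1\frac{d\tau_1}{\tau_1}+R_2\frac{d\tau_2}{\tau_2}+\sum_jM_j\,dm_j,$$
where the matrices are holomorphic on the whole chart. At a point of $A\times\{q\}$ define a linear form on the tangent space of $D_2$ by
$$\ell=\tr\Big(\eta\cdot\big(dR_1+\textstyle\sum_jM_j\,dm_j\big)\Big).$$
Since $\eta$ commutes with the nilpotent matrices $R_i$, at that point we have
\begin{equation}\label{eq traces}
\tr(\eta R_i)=0\quad\text{and}\quad\tr(\eta\,[R_1,\cdot\,])=0.
\end{equation}
A change of frame alters $dR_1$ by a commutator with $R_1$. So $\ell$ does not depend on the frame.

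It does not depend on the coordinates either. Let $\xi$ be tangent to $D_2$ and transverse to $D_1$. Choose a germ $h(t,s)$ of a bidisk through the point with $\D_th(0)=\xi$, such that $\tau_1\circ h$ and $\tau_2\circ h$ are unit multiples of $t$ and $s$. By \eqref{eq traces} the units do not contribute, and
$$\ell(\xi)=\tr\Big(\eta\cdot\D_t\big|_{t=s=0}\,(h^*\theta)(t\D_t)\Big).$$
The right side does not involve the coordinates, and such vectors $\xi$ are dense. So $\ell$ is globally defined on $A\times\{q\}$. Lemma \ref{lem nonsplit} and \eqref{eq traces} give
$$0=\ell(\D_q)=\tr(\eta\,\D_qR_1)+\tr(\eta\,\theta_q).$$

The Jordan type of $R_1$ is constant outside a proper analytic subset of $A\times\tilde C^\circ$. There $\D_qR_1$ is a commutator with $R_1$, and the first term vanishes. The exceptional set contains $A\times\{q\}$ only for a discrete set of $q$. Since $\tr(\eta\,\theta_q)$ is constant on $A$, the first claim follows. For the second take $\eta=\theta_q^k$, $k\ge0$, and use continuity in $q$.
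\end{proof}

\subsection{Variations of Hodge structure}
For a variation of Hodge structure we can choose a better test endomorphism $\eta$.

\begin{prop}\label{prop vhs}
If a $\Delta$-unipotent representation $\rho$ underlies a polarized complex variation of Hodge structure on $\CH^1$, then $\rho(K_\mu)$ is unipotent.
\end{prop}
\begin{proof}
Adding the complex conjugate, we may assume that the variation is real. Set $N_i=\log\rho(T_{a_i})$ and $W=W(N_1+N_2)$. By \cite{Schmid,CKS}, the Hodge filtration $F$ extends to the canonical extension $\mathcal V$ of the flat bundle. Along $f$ the pair $(W,F)$ is a mixed Hodge structure, up to the usual shift of $W$, and $\Gr^W$ is a sum of polarizable real variations on $A\times\tilde C^\circ$. We apply Lemma \ref{lem trace} to $\CE=\Gr_F\mathcal V$, whose residues are induced by multiples of $N_1$ and $N_2$. Fix $q$ outside the discrete set.

Let $\CZ\subset\End(f^*\mathcal V)$ be the common centralizer of $N_1$ and $N_2$, restricted to $A=A\times\{q\}$. The identification of $f^*\mathcal V$ with the nearby local system is well defined up to $\exp(\C N_1+\C N_2)$, which acts trivially on $\CZ$. So $\CZ$ is a graded-polarizable real variation of mixed Hodge structure on $A$, and $\CZ=W_0\CZ$. Morphisms of mixed Hodge structures are strict, so $\Gr_F\CZ$ is the centralizer of the residues in $\End(f^*\CE)$.

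By \cite[\S4]{SZ}, the space $H=H^0(A,\CZ)$ of flat sections is a mixed Hodge substructure of every fiber, and the Hodge spectral sequence degenerates at the first page. Hence
$$\Gr_F^{-1}H=\ker\big(H^0(A,\Gr_F^{-1}\CZ)\to H^0(A,\Gr_F^{-2}\CZ\otimes\Omega^1_A)\big).$$
The map is the commutator with the Higgs field along $A$, so $\theta_q$ lies in its kernel. Thus $\theta_q$ is induced by a flat section $x\in F^{-1}H$.

Let $y$ be the component of type $(-1,1)$ of the image of $x$ in $\Gr_0^WH$. As an endomorphism of $\Gr^W$, it is the Higgs field in the direction $\D_q$. Its adjoint for the Hodge metric is therefore $\bar y$. Lift $\bar y$ to $\tilde\eta\in F^1H$, and let $\eta$ be the induced endomorphism of $f^*\CE$. Computing the trace of $\tilde\eta x$ once on $\Gr_F$ and once on $\Gr^W$, we get from Lemma \ref{lem trace} that
$$0=\tr(\eta\,\theta_q)=\tr(\tilde\eta x)=\tr(\bar yy)=\|y\|^2.$$

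So the Higgs field of $\Gr^W$ vanishes along $\{p\}\times\tilde C^\circ$, and the Hodge metric is flat there. By \eqref{eq Pi}, the group $K_\mu$ acts unitarily on $\Gr^W$. By Lemma \ref{lem pushes}, it is generated by elements acting unipotently. It thus acts trivially on $\Gr^W$.
\end{proof}

\subsection{Arbitrary representations}
It remains to remove the Hodge-theoretic assumption.

\begin{proof}[Proof of Theorem \ref{thm push}]
Let $\mathcal R\subset\Hom(\Gamma,\GL_n(\C))$ be the set of $\Delta$-unipotent representations. It is a union of connected components. Indeed, a split curve $a$ lies in a split tail $\Sigma$ of genus $6$, and $T_a$ is central in the perfect group $\Mod(\Sigma\setminus a)\subset\Gamma$. Taking determinants on generalized eigenspaces, we see that in every $n$-dimensional representation the eigenvalues of $T_a$ are roots of unity of order at most $n$. So they are locally constant.

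Fix $\gamma\in\Pi$, represented by a loop in $\Omega$. We claim that $\rho\mapsto\tr\rho(\gamma)$ is bounded on $\mathcal R$. We may assume that $\rho$ is semisimple, and take the harmonic bundle given by (H1). Pull it back to $\Omega$ by $q\mapsto f_z(p,q,t,s)$.

By Lemma \ref{lem trace}, the eigenvalues of the pulled back Higgs field tend to $0$ uniformly as $t,s\to0$. Choose non-zero $t,s$, depending on $\rho$, so that they are bounded by $1$. By (H2), the norm of the Higgs field along our loop is then bounded independently of $\rho$. The flat connection differs from a unitary one by $\theta+\theta^*$. So the norm of the holonomy, and with it $|\tr\rho(\gamma)|$, is bounded independently of $\rho$. This proves the claim.

A bounded regular function on a connected affine variety is constant. By (H3) and Proposition \ref{prop vhs}, we get $\tr\rho(\gamma)=n$ for all $\rho\in\mathcal R$ and all $\gamma\in\Pi$. So $\rho(\Pi)$ is unipotent. Since $T_{a_1}$ is central in $K_\mu$ and acts unipotently, the theorem follows from \eqref{eq Pi}.
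\end{proof}

\section{Main results}\label{sec main}

\subsection{The complement of a block}
Fix a block $Z$. Let $\Gamma_Z$ consist of those elements of $\Gamma(S\setminus Z)$ whose lift to $\tilde S$ fixes every puncture and is the identity over $Z$. It has finite index in $\Gamma(S\setminus Z)$, and it is normal in
$$\Stab(Z)=\Gamma(S\setminus Z)\cdot\Mod(Z).$$
Note that $\Gamma(S\setminus Z)$ normalizes the pushing group of every special pair in $Z$.

\begin{lem}\label{lem generate N}
The pushing groups of the special pairs in $Z$ generate $\CN$.
\end{lem}
\begin{proof}
We may assume that $Z=Z_m$. The group $\CN'$ that they generate lies in $\CN$ by Lemma \ref{lem pushes}. It contains $\Mod(Z)$, since every non-separating curve in $Z$ is the first curve of a special pair. So it suffices to show that $\CN'$ is normal in $\Gamma$.

By Lemma \ref{lem generators} and Lickorish's generators for $\Mod(Z_{m-1}\bs Z)$, the group $\Gamma$ is generated by $\Gamma(S\setminus Z)$, $\Mod(Z)$ and one twist $T_d$. Here $d$ is the band sum of non-separating curves $d'\subset Z_{m-1}$ and $a_1\subset Z$ along an arc crossing $\D Z$ once.

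Let $a_2$ be the band sum of $a_1$ and $\D Z$ along the same arc. Then $a_1,a_2$ is a special pair, and $T_dT_{d'}^{-1}$ lies in its pushing group. Hence $\Gamma$ is generated by $\CN'$ and $\Gamma(S\setminus Z)$, both of which normalize $\CN'$.
\end{proof}

A finite-dimensional $\Gamma_Z$-module is {\em of Prym type} if each of its composition factors is a subquotient of $V^{\otimes k}$ for some $k\ge0$. This class is closed under subquotients, extensions and tensor products.

\begin{lem}\label{lem prym type}
Let $\rho$ be $\Delta$-unipotent. The algebra spanned by $\rho(\CN)$, on which $\Gamma_Z$ acts by conjugation, is of Prym type.
\end{lem}
\begin{proof}
Let $K_\mu=K_\mu(B,a_1)$ be the pushing group of a special pair in $Z$. The capped surface $\hat B$ is $S\setminus Z$ with a collar added. So $K_\mu/\langle T_{a_1}\rangle$ is the fundamental group of the preimage of $S\setminus Z$ in $\tilde S$, with its natural action of $\Gamma_Z$. The first homology of this preimage maps to $V$, and the kernel is spanned by peripheral classes, which $\Gamma_Z$ fixes. Thus $H_1(K_\mu,\C)$ is of Prym type.

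By Theorem \ref{thm push} and Kolchin's theorem, $\rho$ kills a power of the augmentation ideal $I\subset\C[K_\mu]$. Each $I^k/I^{k+1}$ is a quotient of $H_1(K_\mu,\C)^{\otimes k}$. So the span of $\rho(K_\mu)$ is of Prym type. By Lemma \ref{lem generate N}, our algebra is a finite sum of products of such spans.
\end{proof}

This describes composition factors only. The next result rules out extensions.

\begin{prop}\label{prop semisimple}
If $\rho$ is semisimple and $\Delta$-unipotent, then $\rho(T_{\D Z})=1$ and the restriction of $\rho$ to $\Gamma_Z$ is semisimple.
\end{prop}
\begin{proof}
For a special pair in $Z$, the element $T_{\D Z}T_{a_2}^{-1}$ lies in the pushing group and commutes with $T_{a_2}$. So $\rho(T_{\D Z})$ is unipotent by Theorem \ref{thm push}. Let $N_Z$ be its logarithm.

Let $J$ be the group generated by the twists $T_{\D Z'}$, where $Z'$ ranges over the blocks disjoint from $Z$. It is normal in $\Stab(Z)$ and contained in $\CN\cap\Gamma_Z$. It acts trivially on $V$, because every lift of $\D Z'$ separates $\tilde S$.

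We claim that $\rho(J)$ is unipotent. Let $E$ be a composition factor of $\rho|_{\CN}$. By Burnside's theorem, $\End(E)$ is a quotient of the algebra in Lemma \ref{lem prym type}. So $J$ acts unipotently on $\End(E)$. It follows that $J$ acts on $E$ by a character times a unipotent representation. The character is trivial on the generators of $J$, which proves the claim.

By (H4), the group $\Stab(Z)$ acts semisimply on $\Gr^{W(N_Z)}$. Its normal subgroup $J$ acts unipotently, hence trivially. Now let $Z'$ be a block disjoint from $Z$. Applying the second half of (H4), and then exchanging the two blocks, we get
$$W(N_Z)=W(N_Z+N_{Z'})=W(N_{Z'}).$$

By Lemma \ref{lem connected}, the filtration $W(N_Z)$ does not depend on $Z$. It is therefore $\Gamma$-invariant. As $\rho$ is semisimple, it is isomorphic to the associated graded representation, on which $T_{\D Z}$ acts trivially. So $N_Z=0$.

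This means that $\Gr^{W(N_Z)}$ is $\rho$ itself. Thus $\rho$ is semisimple on $\Stab(Z)$, and hence on its normal subgroup $\Gamma_Z$.
\end{proof}

\subsection{The Lie algebra of the Prym group}
Let $V_j\subset V$ be the homology of the preimage of $Z_j$, and let $V_0$ be the symplectic complement of $V_1\oplus\dots\oplus V_m$. For $I\subset\{1,\dots,m\}$ set
$$V_I=V_0\oplus\bigoplus_{j\in I}V_j,\qquad \Gamma_I=\Gamma\Big(S\setminus\bigcup_{j\notin I}Z_j\Big).$$
Let $\fp_I$ be the derived algebra of $\mathfrak{sp}(V_I)^G=(\Sym^2V_I)^G$. It is a subalgebra of the Lie algebra $\fp$ of $P$.

\begin{lem}\label{lem p}
The following hold.
\begin{enumerate}
\item The Zariski closure of $\Psi(\Gamma_I)$ has Lie algebra $\fp_I$.
\item $\fp_I$ is the sum of the $\fp_{I'}$ with $I'\subset I$ and $|I'|\le2$. For $i\neq j$ we have $\fp_{\{i\}}\cap\fp_{\{j\}}=\fp_\emptyset$.
\item There is a polynomial $d$ of degree at most $2$ with $\dim\fp_I=d(|I|)$.
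\end{enumerate}
\end{lem}
\begin{proof}
Landesman, Litt and Sawin \cite{LLS} proved that the Zariski closure of a Prym representation has identity component $P$ if the base has genus greater than $\max(2e+1,e^2)$, where $e$ is the largest degree of an irreducible representation of $G$. The genus of $Y_0$ exceeds this bound. The group $\Gamma_I$ acts on $V_I$ through the Prym representation of the surface in which the $Z_j$, $j\notin I$, are replaced by disks. It acts on the remaining $V_j$ through a finite group. This gives (1).

By the Chevalley--Weil formula, the multiplicity in $V_I$ of each irreducible representation of $G$ is an affine function of $|I|$, and it is at least $3$. The algebra $\mathfrak{sp}(V_I)^G$ is a product of symplectic, orthogonal and general linear algebras of the multiplicity spaces. The subalgebra $\fp_I$ is cut out by the traces on the general linear factors. This gives (3) and the second half of (2).

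The first half of (2) clearly holds for the spaces $(\Sym^2V_I)^G$. It passes to the $\fp_I$, because the traces can be corrected by elements of $(\Sym^2V_0)^G$.
\end{proof}

\subsection{Superrigidity}
We can now prove the two main theorems.

\begin{proof}[Proof of Theorem \ref{thm super}]
The representation $\Psi$ is $\Delta$-unipotent, and $P$ is semisimple. So we may replace $\rho$ by $\rho\oplus\Psi$ without changing the hypotheses. Then $\rho$ is a semisimple representation, and the Lie algebra $\fl$ of its Zariski closure is semisimple. We must show that the surjection $\pi:\fl\to\fp$ is injective.

By Proposition \ref{prop quotient}, the Zariski closure of $\rho(\CN)$ also has Lie algebra $\fl$. Hence $\fl$ lies in the span of $\rho(\CN)$, and it is generated by the logarithms of the twists about split curves.

Let $\fl_I\subset\fl$ be the Lie algebra of the Zariski closure of $\rho(\Gamma_I)$. We claim that
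\begin{equation}\label{eq local}
\pi:\fl_I\to\fp_I\ \text{ is an isomorphism whenever } |I|<m.
\end{equation}
It is onto by Lemma \ref{lem p}. Choose $j\notin I$ and set $Z=Z_j$, so that a subgroup of finite index in $\Gamma_I$ lies in $\Gamma_Z$. By Lemma \ref{lem prym type} and Proposition \ref{prop semisimple}, the $\Gamma_Z$-module $\fl$ is a direct sum of subquotients of tensor powers of $V$. The same is then true of $\fl$ as a module for the Zariski closure of $\rho(\Gamma_Z)$. So an element of $\fl_I$ which acts as zero on $V$ is central in $\fl$, and therefore vanishes. This proves \eqref{eq local}.

Let $\mathfrak e$ be the sum of the $\fl_I$ with $|I|\le2$. Since $m\ge5$, it follows from \eqref{eq local} and Lemma \ref{lem p} that $\fl_I\subset\mathfrak e$ whenever $|I|\le4$. The group $\Gamma_I$ maps $\fl_{I'}$ into $\fl_{I\cup I'}$. So $\mathfrak e$ is invariant under all the $\Gamma_I$ with $|I|\le2$, and these generate $\Gamma$ by Lemma \ref{lem generators}.

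Thus $\mathfrak e$ is a $\Gamma$-invariant ideal. It contains the logarithm of the twist about a split curve in $Z_1$, and hence that of every twist about a split curve. So $\mathfrak e=\fl$.

We bound $\dim\mathfrak e$ by starting with $\fl_\emptyset$, adding the $\fl_{\{i\}}$, and then adding the $\fl_{\{i,j\}}$. By \eqref{eq local} and Lemma \ref{lem p},
$$\dim\fl\le d(0)+m\big(d(1)-d(0)\big)+\binom m2\big(d(2)-2d(1)+d(0)\big).$$
As $d$ has degree at most $2$, the right side equals $d(m)=\dim\fp$. So $\pi$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho$ be the monodromy of the variation defining $\Phi$. The identity component of its Zariski closure is semisimple \cite[\S4.2]{Deligne1}, \cite{Schmid}. By Theorem \ref{thm super}, the identity component $L$ of the Zariski closure of the image of $\rho\oplus\Psi$ is a finite cover of $P$. Pass to a finite cover of $\CH$ which is a manifold and on which the monodromy lies in $L(\R)^0$.

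Decompose $\rho=\bigoplus_jE_j\otimes M_j$, where the $E_j$ are distinct irreducible representations of $L$ and the $M_j$ are multiplicity spaces. By Zariski density, the $E_j$ are distinct irreducible local systems. Each of them carries a homogeneous polarized complex variation of Hodge structure on $\mathfrak H^G$ \cite{Zucker}, which we pull back by $\Jac$.

By \cite[Proposition 1.13]{Deligne2}, a polarizable complex variation on an irreducible local system is unique up to a shift. Moreover, our decomposition is one of complex variations, for suitable constant Hodge structures on the $M_j$. Hence $\Phi=\phi\circ\Jac$, where $\phi$ is an $L(\R)^0$-equivariant holomorphic map from $\mathfrak H^G$ to a flag variety.

The image of $\phi$ is a single orbit of $L(\R)^0$, and it meets $\CD$. This group preserves the real structure and the polarization, so $\phi$ takes values in $\CD$.
\end{proof}

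\subsection{Examples}
We end by showing that the hypotheses are needed.

\begin{ex}[Other covers]
Associate to $\tilde X\to X$ the Jacobian of the mod $2$ homology cover of $X$. The boundary of a block lifts to non-separating curves in that cover, so its twist has monodromy of infinite order. The same twist lies in $\ker\Psi$. So this period map does not come from the Jacobian of $\tilde X$, and the hypothesis at $\Delta$ cannot be omitted.
\end{ex}

\begin{ex}[Extensions]
The action of $\Mod(S)$ on the quotient of $\C[\pi_1(S)]$ by the fourth power of the augmentation ideal restricts to a $\Delta$-unipotent representation of $\Gamma$. Here the twist about the boundary of a block has infinite order. So Proposition \ref{prop semisimple} and the conclusion of Theorem \ref{thm super} fail for representations of $\Gamma$ which are not semisimple.
\end{ex}

\begin{ex}[Small genus]
If $G$ is trivial and $(g,r)=(0,4)$, then $\Delta$ is empty and $V=0$. The Legendre family of elliptic curves nevertheless has a non-constant period map on $\CH=\CM_{0,4}$.
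\end{ex}

\end{document}
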